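\documentclass[reqno,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\bP{\overline{\mathbb{P}}}
\def\bX{\overline{X}}
\def\bn{\overline{\nabla}}
\def\Ob{\overline{\Omega}}
\def\D{\mathcal{D}}
\def\C{\mathcal{C}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\U{\mathcal{U}}
\def\Y{\mathcal{Y}}
\def\Z{\mathcal{Z}}
\def\id{\mathrm{id}}
\def\II{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{Exact controllability properties of the ideal MHD equations with a localized mechanical force}
\author{Claude}
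\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the internal controllability of the incompressible ideal magnetohydrodynamic equations in a smooth bounded domain of $\RR^d$, $d\geq 2$, or on the torus. The only control is a force in the momentum equation. It is supported in a fixed open set, which may be arbitrarily small provided that it meets each component of the boundary. We prove that, in any time and for smooth data of any size, one can prescribe exactly both the final velocity and the final position of every particle. Hence the frozen-in law is the only obstruction to controlling the magnetic field. The result also covers the inviscid Boussinesq system and incompressible neo-Hookean elastodynamics. The proof treats the field as a second order memory term and sets the fluid in motion so that, seen from the particles, the control region moves and sweeps the domain.
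\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $d\geq 2$, let $\Omega$ be a bounded connected open subset of $\RR^d$ with smooth boundary, or the torus $\TT^d$, and let $Q:=(0,T)\times\Omega$. We consider the equations of ideal magnetohydrodynamics (MHD)
\begin{align}\label{mhd}
\begin{cases}
u_t+u\cdot\nabla u+\nabla p=B\cdot\nabla B+f & \text{in } Q,\\
B_t+u\cdot\nabla B=B\cdot\nabla u,\qquad \dv u=\dv B=0 & \text{in } Q,\\
u\cdot n=B\cdot n=0 & \text{on } (0,T)\times\partial\Omega,\\
u(0)=u^0,\quad B(0)=B^0 & \text{in }\Omega.
\end{cases}
\end{align}
Here $u$ is the velocity, $B$ the magnetic field, $p$ the total pressure and $n$ the outer normal. The control $f$ is a force supported in a fixed, relatively open set $\omega\subset\Ob$. No control acts on the equation for $B$.

System \eqref{mhd} is the basic model for a perfectly conducting fluid. If $X(t)$ is the flow map of $u$, the second equation says that the field is frozen in the fluid:
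\begin{align}\label{frozen}
B(t)=X(t)_*B^0,\qquad\text{that is,}\qquad B(t,X(t,a))=\nabla X(t,a)B^0(a).
\end{align}
So a force can only lead to fields of the form $\phi_*B^0$, where $\phi$ is a volume preserving diffeomorphism isotopic to the identity. We ask whether a localized force can produce all of them, together with an arbitrary velocity.

When $B=0$, the exact controllability of the velocity was proved by Coron \cite{Coron} for $d=2$ and by Glass \cite{Glass} for $d=3$, using the return method. For ideal MHD, exact boundary controllability has been obtained in rectangular geometries by Rissel and Wang \cite{RW} and by Kukavica, Novack and Vicol \cite{KNV}, in planar domains by Rissel \cite{Rissel}, and in three-dimensional domains, for data admitting suitable extensions, by Kukavica and O\.za\'nski \cite{KO}. In these works the controls also act on the magnetic field, which can be removed from the domain and replaced. The same is true of the temperature in the result of \cite{FSS} on the inviscid Boussinesq system. With a force alone nothing can be removed: a nonzero field stays nonzero, and so do its Alfv\'en waves.

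By \eqref{frozen}, our question is one of controlling the positions of the particles. For the Euler equations, this Lagrangian problem was studied by Glass and Horsin \cite{GH1,GH2}, who use boundary controls to carry a curve or a surface \emph{approximately} onto another one. Approximate controllability results for transported scalars are given in \cite{KNRT}. To our knowledge, exact controllability of \eqref{mhd} by a localized force alone was not known, even for small data.

In this paper we answer the question completely for smooth data. We show in Theorem \ref{t:main} that $u(T)$ and $X(T)$ can be prescribed exactly, for every $T>0$, with no smallness assumption and no restriction on the topology of $\Omega$.

Our starting point is the work of Biccari and Micu \cite{BM} on the wave equation with the memory term $\int_0^ty_{xx}\,ds$. They observe that the memory must be controlled along with the state, that it creates waves which do not propagate, and that these waves are reached by a control whose support moves (see also \cite{MRR,CRZ,LZZ}). The magnetic field is a memory of the same kind. Indeed, linearizing \eqref{mhd} on $\TT^d$ at $u=0$, $B=e_1$, and eliminating the field, we find
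\begin{align}\label{memory}
u_t-\int_0^t\partial_1^2u(\tau)\,d\tau+\nabla p=f .
\end{align}
The waves that oscillate across the field lines do not propagate, and \eqref{memory} is not even approximately controllable from a small fixed set.

We keep $\omega$ fixed and move the fluid instead. In Lagrangian coordinates the control region becomes $X(t)^{-1}(\omega)$, and we choose a motion along which it sweeps $\Ob$. In the same coordinates \eqref{mhd} is a semilinear wave equation on the group of diffeomorphisms, a point of view which goes back to \cite{Newcomb,EM,Ebin}. The moment method of \cite{BM} is not available here. We replace it by a cut-off that travels with the control region, and we correct the resulting error with explicit controls for the Euler equations.

The plan is the following. Section \ref{s:setting} contains the functional setting, the Lagrangian formulation and the main result. In Section \ref{s:motion} we construct the motion which makes the control region move. Section \ref{s:lin} describes the system linearized along this motion, and Section \ref{s:lincontrol} solves the linear control problem. The main result is proved in Section \ref{s:control}. Finally, Section \ref{s:loc} shows that both the motion and our assumption on $\omega$ are needed.

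\section{Functional setting, Lagrangian formulation and main result}\label{s:setting}

At no extra cost we treat $m\geq0$ frozen-in fields and a transported scalar $\vartheta$. For a fixed $g\in\RR^d$, consider
\begin{align}\label{sys}
\begin{cases}
\displaystyle u_t+u\cdot\nabla u+\nabla p=\sum_{k=1}^mB_k\cdot\nabla B_k+\vartheta g+f,\\
\partial_tB_k+u\cdot\nabla B_k=B_k\cdot\nabla u,\qquad \vartheta_t+u\cdot\nabla\vartheta=0,\\
\dv u=\dv B_k=0,\qquad u\cdot n=B_k\cdot n=0\ \text{ on }\partial\Omega,\\
(u,B_k,\vartheta)(0)=(u^0,B_k^0,\vartheta^0).
\end{cases}
\end{align}
System \eqref{mhd} is the case $m=1$, $g=0$.

We fix an integer $s>d/2+2$ and write $\|\cdot\|_\sigma$ for the norm of $H^\sigma=H^\sigma(\Omega)$, for scalar or vector functions. Solutions of \eqref{sys} in $C([0,T];H^s)$ are unique, by the usual $L^2$ estimate. We denote by $V^\sigma$, $\sigma\leq\infty$, the space of divergence free fields in $H^\sigma$ tangent to $\partial\Omega$, and by $\PP$ the Leray projection, which maps $H^\sigma$ onto $V^\sigma$. We recall the div-curl estimate (see \cite{BB,Schwarz})
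\begin{align}\label{divcurl}
\|v\|_\sigma\leq C\big(\|\dv v\|_{\sigma-1}+\|\curl v\|_{\sigma-1}+\|v\cdot n\|_{H^{\sigma-1/2}(\partial\Omega)}+\|v\|_0\big),
\end{align}
which includes the assertion that $v\in H^\sigma$ when the right hand side is finite. On the torus all boundary terms are omitted, and a diffeomorphism is identified with a lift $\id+{}$periodic.

Let $\D^s$ be the group of volume preserving $H^s$ diffeomorphisms of $\Ob$. We use the following facts from Ebin and Marsden \cite{EM}. The set $\D^s$ is a topological group and a smooth submanifold of $H^s(\Omega;\RR^d)$, with tangent spaces $T_X=\{v\circ X: v\in V^s\}$. Composition $(F,X)\mapsto F\circ X$ is continuous from $H^s\times\D^s$ to $H^s$. For $\sigma\leq s$, the map $F\mapsto F\circ X$ is bounded on $H^\sigma$, locally uniformly in $X$. We denote by $\D_0$ the set of smooth diffeomorphisms which can be joined to $\id$ by a smooth path of volume preserving diffeomorphisms of $\Ob$.

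For $X\in\D^s$ we set $\nabla_X=(\nabla X)^{-\top}\nabla$, and we define $\dv_X$ and $\curl_X$ accordingly. We also set $\PP_XF=(\PP(F\circ X^{-1}))\circ X$. Finally, $\varrho\in C^\infty(\RR^d)$ is a function equal to the signed distance to $\partial\Omega$ near $\partial\Omega$. The next lemma is essentially contained in \cite{EM}.

\begin{lemma}\label{l:proj}
The map $X\mapsto\PP_X$ is smooth from $\D^s$ to $\mathcal L(H^s)$.
\end{lemma}

\begin{proof}
We have $\PP_XF=F-\nabla_Xq$, where $\int\nabla_Xq\cdot\nabla_Xq'=\int F\cdot\nabla_Xq'$ for all $q'\in H^1$. By the Lax--Milgram theorem, $X\mapsto\PP_X$ is smooth with values in $\mathcal L(L^2)$. The operator
\begin{align*}
\Lambda_Xv=\big(\dv_Xv,\ \curl_Xv,\ \nabla\varrho(X)\cdot v|_{\partial\Omega},\ v\big),
\end{align*}
from $H^s$ to $H^{s-1}\times H^{s-1}\times H^{s-1/2}(\partial\Omega)\times L^2$, depends smoothly on $X$ and is bounded below by \eqref{divcurl}. Hence its left inverse $(\Lambda_X^*\Lambda_X)^{-1}\Lambda_X^*$ is smooth in $X$. It remains to apply this left inverse to the identity $\Lambda_X\PP_XF=(0,\curl_XF,0,\PP_XF)$.
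\end{proof}

Given $B_1^0,\dots,B_m^0\in V^\infty$, we introduce the notation
\begin{align*}
D_k=B_k^0\cdot\nabla,\qquad \Box=\partial_t^2-\sum_kD_k^2,\qquad \beta=\sum_k\|B_k^0\|_{C^{s+4}}.
\end{align*}
Until Section \ref{s:control} we assume $\beta\leq1$, and \emph{the constants $C$ do not depend on the fields $B_k^0$}. The energy norm is
\begin{align*}
|Y(t)|_\sigma=\|Y(t)\|_\sigma+\|Y_t(t)\|_\sigma+\sum_k\|D_kY(t)\|_\sigma .
\end{align*}
The energy class $\Z^\sigma$ consists of the functions $Y\in C^1([0,1];H^\sigma)\cap C^2([0,1];H^{\sigma-1})$ with $D_kY\in C([0,1];H^\sigma)$.

In the unknowns $v=Y_t$ and $w_k=D_kY$, the equation $\Box Y=0$ is the symmetric hyperbolic system $v_t=\sum_kD_kw_k$, $\partial_tw_k=D_kv$. It generates a group on $H^\sigma(\Omega)$, without boundary conditions. Indeed, one extends the coefficients and the data to $\RR^d$, solves there and restricts to $\Omega$. Since the $B_k^0$ are tangent to $\partial\Omega$, the $L^2(\Omega)$ energy identity shows that the result does not depend on the extension. The system also generates a group on $H^\sigma(\partial\Omega)$. In both cases, for $1\leq\sigma\leq s+1$,
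\begin{align}\label{wave}
|Y(t)|_\sigma\leq C\Big(|Y(t_0)|_\sigma+\Big|\int_{t_0}^t\|\Box Y(\tau)\|_\sigma\,d\tau\Big|\Big),\qquad t,t_0\in[0,1].
\end{align}

Let $\pi$ be the nearest point projection onto $\D^s$ for the $H^s$ scalar product. It is smooth on a neighborhood of $\D^s$. On this neighborhood we set $\PP_X:=\PP_{\pi(X)}$ and $\II_X(v):=(d\PP_X[v])v$. Suppose that $X\in\D^s$ and $v\in T_X$. Differentiating $\PP_X^2=\PP_X$ gives $\PP_X\II_X(v)=0$. Moreover, $\II_X(v)$ is the normal part $(I-\PP_X)X''$ of the acceleration of any smooth curve in $\D^s$ passing through $X$ with velocity $v$.

Let $(\bar u,\bar p)$ be a smooth solution on $[0,1]$ of the Euler equations with a smooth force $\bar f$, and let $\bX$ be its flow map, so that
\begin{align}\label{euler}
\bX_{tt}=(\bar f-\nabla\bar p)\circ\bX .
\end{align}
We extend $\bar f$ and $\bar p$ smoothly outside $\Ob$. The Lagrangian equation that we study is
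\begin{align}\label{lag}
\Box X=\II_X(X_t)-\sum_k\II_X(D_kX)+\PP_X(\bar f\circ X+S),\qquad S\in C([0,1];H^s).
\end{align}
The path $\bX$ solves \eqref{lag} with $S=\bar S:=-\sum_kD_k^2\bX$. The tangential part of this statement follows from \eqref{euler}. The normal part follows by considering the curves $t\mapsto\bX(t)$ and $\tau\mapsto\bX(t)\circ e^{\tau B_k^0}$ in $\D^s$.

To measure the distance from $\D^s$ we use the smooth map
\begin{align*}
\C(X)=\big(\log\det\nabla X,\ \varrho\circ X|_{\partial\Omega}\big)\in\Y:=H^{s-1}(\Omega)\times H^{s-1/2}(\partial\Omega),
\end{align*}
and the defect
\begin{align*}
\Delta(t)=\|\C(X)\|_\Y+\|\partial_t\C(X)\|_\Y+\sum_k\|D_k\C(X)\|_\Y.
\end{align*}
For $X\in\D^s$ we have $d\C(X)v=(\dv_Xv,\,n(X)\cdot v)$, whose kernel is $T_X$. Since $(I-\PP)v$ is the gradient of the solution of a Neumann problem, we have, locally uniformly in $X\in\D^s$,
\begin{align}\label{normal}
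\|(I-\PP_X)v\|_s\leq C\|d\C(X)v\|_\Y .
\end{align}

\begin{theorem}\label{t:wp}
There exist $\delta,C>0$, independent of the fields $B_k^0$, with the following properties. Let $t_0\in\{0,1\}$, and prescribe $(X,X_t)(t_0)$ and $S$ so that
\begin{align*}
|(X-\bX)(t_0)|_s+\sup_t\|S-\bar S\|_s<\delta.
\end{align*}
\begin{enumerate}
\item Equation \eqref{lag} has a unique solution with $X-\bX\in\Z^s$. It is a $C^2$ function of the data and of $S$ for the norm $\sup_t|\cdot|_s$, and its first two derivatives are bounded by $C$.
\item For all $t\in[0,1]$,
\begin{align}\label{defect}
\|X-\pi(X)\|_s+\|\PP_X(\Box X-\bar f\circ X-S)\|_s\leq C\Delta(t)\leq C^2\Delta(t_0).
\end{align}
\item Let $t_0=0$, $X(0)=\id$, $X_t(0)=u^0\in V^s$ and $S=\vartheta^0g+F$. Then $X(t)\in\D^s$, and
\begin{align*}
u=X_t\circ X^{-1},\qquad B_k=X_*B_k^0,\qquad \vartheta=\vartheta^0\circ X^{-1}
\end{align*}
solve \eqref{sys} in $C([0,1];H^s)$ with the force $f=\bar f+F\circ X^{-1}$.
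\end{enumerate}
The same statements hold with $s+1$ in place of $s$.
\end{theorem}

\begin{proof}
(1) Write \eqref{lag} as a first order system for $(X,v,w_k)=(X,X_t,D_kX)$. The linear part generates a group which is bounded uniformly by \eqref{wave}. The nonlinear part does not involve the fields $B_k^0$. It is a polynomial in $(v,w_k,S)$ whose coefficients are smooth in $X$, by Lemma \ref{l:proj}. These coefficients and their first three derivatives are bounded on a neighborhood of the compact set $\bX([0,1])$. Thus (1) follows from Duhamel's formula, Picard iteration and Gronwall's inequality. The relations $w_k=D_kX$ are preserved because $\partial_t(w_k-D_kX)=0$.

(2) The flow of $B_k^0$ preserves the volume and the boundary. Hence $\C(X\circ e^{\tau B_k^0})=\C(X)\circ e^{\tau B_k^0}$. Since $s-1>d/2+1$, the map $\C$ is also smooth on $H^{s-1}$, with values in the corresponding space, and we may differentiate this identity twice in $\tau$. We obtain $D_k\C(X)=d\C(X)w_k$ and
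\begin{align*}
\Box\,\C(X)=d\C(X)\Box X+d^2\C(X)(v,v)-\sum_kd^2\C(X)(w_k,w_k)=:R .
\end{align*}
After substituting \eqref{lag}, $R$ is a smooth $\Y$-valued function of $(X,v,w_k,S)$. It vanishes on the set
\begin{align*}
\Sigma=\{X\in\D^s,\ v\in T_X,\ w_k\in T_X\}.
\end{align*}
Indeed, $d\C(X)\PP_X=0$ on $\D^s$, and differentiating this identity in the direction $v\in T_X$ gives $d^2\C(X)(v,v)+d\C(X)\II_X(v)=0$. The same holds for each $w_k$.

We claim that the distance from $(X,v,w_k)$ to $\Sigma$ is at most $C\Delta$. The vector $X-\pi(X)$ is orthogonal in $H^s$ to $T_{\pi(X)}$. So \eqref{normal} and Taylor's formula give
\begin{align*}
\|X-\pi(X)\|_s\leq C\|d\C(\pi(X))(X-\pi(X))\|_\Y\leq C\|\C(X)\|_\Y+C\|X-\pi(X)\|_s^2 .
\end{align*}
The last term is absorbed if $\delta$ is small. Next, by \eqref{normal},
\begin{align*}
\|v-\PP_Xv\|_s\leq C\|d\C(X)v\|_\Y+C\|X-\pi(X)\|_s\leq C\Delta,
\end{align*}
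and likewise for $w_k$. This proves the claim.

It follows that $\|R\|_\Y\leq C\Delta$. Then \eqref{wave}, on $\Omega$ and on $\partial\Omega$, and Gronwall's inequality give $\Delta(t)\leq C\Delta(t_0)$. Finally,
\begin{align*}
\PP_X(\Box X-\bar f\circ X-S)=\PP_X\Big(\II_X(v)-\sum_k\II_X(w_k)\Big)
\end{align*}
also vanishes on $\Sigma$, and \eqref{defect} follows.

(3) Here $\Delta(0)=0$. Hence $X(t)\in\D^s$ and $\PP_X(\Box X-\bar f\circ X-S)=0$. Since $X_{tt}=(u_t+u\cdot\nabla u)\circ X$, $D_kX=B_k\circ X$ and $D_k^2X=(B_k\cdot\nabla B_k)\circ X$, this is the first equation in \eqref{sys}. The others hold by construction.
\end{proof}

As in \cite{BM,LZZ}, the notion of controllability has to include the memory. Here the whole memory is carried by the flow map.

\begin{definition}\label{d:control}
System \eqref{sys} is exactly controllable in the Lagrangian sense in time $T$ if the following holds. For all $u^0,u^1,B_k^0\in V^\infty$, $\vartheta^0\in C^\infty(\Ob)$ and $\phi\in\D_0$, and for every integer $s>d/2+2$, there exists $f\in C([0,T];H^s)$, with compact support in $(0,T)\times\omega$, such that \eqref{sys} has a solution in $C([0,T];H^s)$ whose velocity $u$ and flow map $X$ satisfy
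\begin{align*}
u(T)=u^1,\qquad X(T)=\phi .
\end{align*}
\end{definition}

We can now state our main result.

\begin{theorem}\label{t:main}
Let $\omega$ be a nonempty relatively open subset of $\Ob$ which meets every connected component of $\partial\Omega$. Then \eqref{sys} is exactly controllable in the Lagrangian sense in every time $T>0$.
\end{theorem}

On the torus, $\omega$ is any nonempty open set. In view of \eqref{frozen}, we obtain the following description of the reachable states.

\begin{corollary}\label{c:mhd}
Let $\omega$ be as above, $T>0$ and $u^0,u^1,B^0,B^1\in V^\infty$. If $B^1=\phi_*B^0$ for some $\phi\in\D_0$, then a force supported in $\omega$ drives the solution of \eqref{mhd} from $(u^0,B^0)$ to $(u^1,B^1)$ in time $T$. Conversely, if a smooth solution joins these two states, with any force and in any time, then $B^1$ has this form.
\end{corollary}

\section{A motion of the fluid which makes the control move}\label{s:motion}

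Let $\Gamma$ be the group of diffeomorphisms of $\Ob$ generated by the flows of the fields $\PP w$, with $w\in C_c^\infty(\omega\cap\Omega;\RR^d)$. These fields are potential outside $\omega$. The next lemma is a version of the basic construction of the return method \cite{Coron,Glass}.

\begin{lemma}\label{l:orbit}
For every $x\in\Ob$ there exists $\phi\in\Gamma$ such that $\phi(x)\in\omega$.
\end{lemma}

\begin{proof}
Call a stratum either $\Omega$ or a component of $\partial\Omega$. Each stratum is connected, is invariant under $\Gamma$ and meets $\omega$. We first show that, for $x\notin\omega$, the vectors $\PP w(x)$ span the tangent space at $x$ to its stratum.

Let $e$ be a vector of this tangent space which is orthogonal to all of them. Fix $r>d$. For $h\in L^r(\Omega)$, let $q_h\in W^{2,r}(\Omega)\subset C^1(\Ob)$ solve
\begin{align*}
\dv\nabla q_h=h-\frac1{|\Omega|}\int_\Omega h,\qquad \partial_nq_h=0.
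\end{align*}
The functional $h\mapsto e\cdot\nabla q_h(x)$ is represented by some $\gamma\in L^{r'}(\Omega)$. Thus
\begin{align}\label{dipole}
\int_\Omega\gamma\,\dv\nabla q=e\cdot\nabla q(x)\qquad\text{for all } q\in C^\infty(\Ob)\text{ with }\partial_nq=0 .
\end{align}
In particular, $\gamma$ is harmonic in the connected set $\Omega\setminus\{x\}$. For $w\in C_c^\infty(\omega\cap\Omega;\RR^d)$ we have $\PP w=w-\nabla q_{\dv w}$ and $w(x)=0$. Therefore
\begin{align*}
\int_\Omega\gamma\dv w=-e\cdot\PP w(x)=0.
\end{align*}
So $\gamma$ is locally constant in $\omega\cap\Omega$, and by analyticity it is constant in $\Omega\setminus\{x\}$. The left hand side of \eqref{dipole} then vanishes. Since $e$ is tangent to the stratum, we may choose $q$ with $\partial_nq=0$ and $\nabla q(x)=e$. Hence $e=0$.

Composing finitely many flows and using the inverse function theorem, we deduce that the orbit of any $x\notin\omega$ contains a neighborhood of $x$ in its stratum. The set of points whose orbit avoids $\omega$ is therefore open in each stratum. It is also closed, and it contains no whole stratum. So it is empty.
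\end{proof}

\begin{lemma}\label{l:ref}
There exist $\bar w\in C_c^\infty((0,1)\times(\omega\cap\Omega);\RR^d)$ and $\chi\in C^\infty([0,1]\times\Ob)$ such that the field $\bar u=\PP\bar w$ and its flow map $\bX$ have the following properties.
\begin{enumerate}
\item $\bX(t)=\id$ for $t$ near $0$ and for $t$ near $1$.
\item $\chi=0$ for $t$ near $0$, $\chi=1$ for $t$ near $1$, and $\bX(t,a)\in\omega$ for all $(t,a)\in\supp\chi_t$.
\item $\bar u$ solves the Euler equations with a smooth force $\bar f$. Both $\bar f$ and the vorticity $W=\nabla\bar u-(\nabla\bar u)^\top$ are supported in $\supp\bar w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:orbit} and compactness, there exist $\phi_1,\dots,\phi_J\in\Gamma$ such that the sets $\phi_j^{-1}(\omega)$ cover $\Ob$. Let $(b_j)$ be a smooth partition of unity subordinate to this cover.

Each $\phi_j$ is a finite product of flows of fields $\PP w$. We run these flows one after the other, with smooth time factors of compact support, and so go from $\id$ to $\phi_j$. We stay at rest in the position $\phi_j$ during an open interval $I_j$, and then retrace the path back to $\id$. Doing this for $j=1,\dots,J$ inside $(0,1)$ defines $\bar w$ and gives (1).

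Let $h_j(t)$ be a smooth function going from $0$ to $1$, with $\supp h_j'\subset I_j$. Then $\chi=\sum_jh_j(t)b_j(a)$ satisfies (2).

Finally, $\bar u-\bar w$ is a gradient, so $W=\nabla\bar w-(\nabla\bar w)^\top$. Since $\bar u\cdot\nabla\bar u=W\bar u+\frac12\nabla|\bar u|^2$, we may take $\bar f=\bar w_t+W\bar u$.
\end{proof}

From now on $\bX$, $\bar u$, $\bar p$ and $\bar f$ denote this motion, which does not depend on the data. The function $\chi$ switches each particle from $0$ to $1$ at moments when it lies in $\omega$.

\section{Characterization of the control problem: the linearized system}\label{s:lin}

We write $\bP=\PP_{\bX(t)}$ and $\bn=\nabla_{\bX(t)}$, and we say that a function $Y$ is \emph{tangent} if $d\C(\bX)Y=0$ for all $t$. We set $\M=(\nabla^2\bar p-\nabla\bar f)\circ\bX$. The linearized system is
\begin{align}\label{lin}
\bP(\Box Y+\M Y)=\bP S,\qquad Y\text{ tangent}.
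\end{align}
Its data at $t=0$ or $t=1$ are taken in the Banach space
\begin{align*}
\E^\sigma=\{\xi=(\xi_0,\xi_1)\in V^\sigma\times V^\sigma:\ D_k\xi_0\in H^\sigma\},\qquad
\|\xi\|_{\E^\sigma}=\|\xi_0\|_\sigma+\|\xi_1\|_\sigma+\sum_k\|D_k\xi_0\|_\sigma .
\end{align*}

\begin{lemma}\label{l:lin}
Let $\sigma\in\{s,s+1\}$, $t_0\in\{0,1\}$, $\xi\in\E^\sigma$ and $S\in C([0,1];H^\sigma)$. Then \eqref{lin} has a unique solution $Y\in\Z^\sigma$ with $(Y,Y_t)(t_0)=\xi$, and
\begin{align}\label{linest}
\sup_t\big(|Y(t)|_\sigma+\|\Box Y(t)\|_\sigma\big)\leq C\big(\|\xi\|_{\E^\sigma}+\sup_t\|S(t)\|_\sigma\big).
\end{align}
Moreover, $Y$ is the derivative at $\bX$, in the direction $(\xi,S)$, of the solution map of Theorem \ref{t:wp}.
\end{lemma}

\begin{proof}
We take $\sigma=s$, the other case being identical. Let $X^\lambda$ solve \eqref{lag} with data $(\id+\lambda\xi_0,\lambda\xi_1)$ at $t_0$ and source $\bar S+\lambda S$. Let $Y=\partial_\lambda X^\lambda|_{\lambda=0}$ and $\ell=d\C(\bX)Y$.

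The triple $(\C(X^\lambda),\partial_t\C(X^\lambda),D_k\C(X^\lambda))$ is a $C^2$ function of $\lambda$ with values in $\Y^{m+2}$. It vanishes at $\lambda=0$, where its derivative is $(\ell,\ell_t,D_k\ell)$. This derivative is zero at $t_0$, because $\bX=\id$ near $t_0$ and $\xi_0,\xi_1\in V^s$. Hence $\Delta(t_0)=O(\lambda^2)$. By \eqref{defect}, $\Delta(t)=O(\lambda^2)$ for all $t$, so $Y$ is tangent. Also by \eqref{defect},
\begin{align*}
\PP_{X^\lambda}\big(\Box X^\lambda-\bar f\circ X^\lambda-\bar S-\lambda S\big)=O(\lambda^2).
\end{align*}
At $\lambda=0$ the bracket equals $-\nabla\bar p\circ\bX$, by \eqref{euler}. Since $\PP_X(\nabla\bar p\circ X)=0$ for every $X\in\D^s$, we have
\begin{align*}
d\PP_{\bX}[Y](\nabla\bar p\circ\bX)=-\bP\big((\nabla^2\bar p\circ\bX)Y\big).
\end{align*}
Differentiating in $\lambda$ now gives \eqref{lin}.

Conversely, let $Y\in\Z^s$ be any solution of \eqref{lin}. Since $Y$ is tangent,
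\begin{align*}
d\C(\bX)\Box Y=-[\Box,d\C(\bX)]Y.
\end{align*}
In $\Omega$, the right hand side is a sum of first order differential operators in space applied to $Y$, $Y_t$ and $D_kY$. On $\partial\Omega$, it is a sum of smooth multiples of their traces. By elliptic regularity for the Neumann problem, as in \eqref{normal}, we obtain $\|(I-\bP)\Box Y\|_s\leq C|Y|_s$. Together with \eqref{lin}, this gives $\|\Box Y\|_s\leq C(|Y|_s+\|S\|_s)$. Then \eqref{wave} and Gronwall's inequality yield \eqref{linest}, and hence uniqueness.
\end{proof}

For $S\in C([0,1];H^s)$ we set
\begin{align*}
LS=(Y(1),Y_t(1))\in\E^s,
\end{align*}
where $Y$ solves \eqref{lin} with zero data at $t=0$. The linear control problem consists in finding a right inverse of $L$ whose values are supported in the moving region $\bX(t)^{-1}(\omega)$.

\section{The linear control problem}\label{s:lincontrol}

We use the Hodge--Morrey--Friedrichs decomposition \cite[Section 2.4]{Schwarz}. The space $\mathcal H$ of curl free fields in $V^\infty$ has finite dimension, and every $z\in V^\infty$ is an $L^2$-orthogonal sum
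\begin{align}\label{hodge}
z=h+\dv A,\qquad h\in\mathcal H,
\end{align}
where $A$ is a smooth antisymmetric matrix field with $An=0$ on $\partial\Omega$. Conversely, $\dv A\in V^\infty$ for every such $A$.

The elements of $\mathcal H$ have harmonic components, so no nonzero one vanishes on $\omega\cap\Omega$. Hence there is a finite dimensional space $\mathcal W\subset C_c^\infty(\omega\cap\Omega;\RR^d)$ whose $L^2$ projection onto $\mathcal H$ is all of $\mathcal H$. We fix a closed interval $I_0\subset(0,1)$, with nonempty interior, on which $\bX=\id$. Let $\K$ be the union of the three sets
\begin{align*}
\supp\chi_t,\qquad I_0\times\bigcup_{w\in\mathcal W}\supp w,\qquad \{(t,a):(t,\bX(t,a))\in\supp\bar w\}.
\end{align*}
It is a compact subset of $(0,1)\times\Ob$, and $\bX(t,a)\in\omega$ for all $(t,a)\in\K$. Our space of controls is
\begin{align*}
\U=\{F\in C([0,1];H^s):\ \supp F\subset\K\}.
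\end{align*}

We begin with the problem without fields, which can be solved explicitly.

\begin{lemma}\label{l:euler}
For all $z_0,z_1\in V^\infty$ there exist a smooth $F\in\U$ and a smooth tangent $Y$ such that
\begin{align}\label{lineuler}
\bP(Y_{tt}+\M Y)=\bP F,\qquad (Y,Y_t)(0)=0,\qquad (Y,Y_t)(1)=(z_0,z_1).
\end{align}
\end{lemma}

\begin{proof}
Let $v(t)\in V^\infty$ be smooth in time and zero near $t=0$. Denote by $\bX^*v=(\nabla\bX)^{-1}v\circ\bX$ its pull-back, and set
\begin{align*}
Y(t)=\nabla\bX(t)\int_0^t\bX(\tau)^*v(\tau)\,d\tau .
\end{align*}
Then $Y$ is tangent, has zero initial data, and $(Y,Y_t)(1)=\big(\int_0^1\bX^*v\,d\tau,\ v(1)\big)$. Moreover, $Y_t=v\circ\bX+(\nabla\bar u\circ\bX)Y$. Differentiating once more and using $\bar u_t+\bar u\cdot\nabla\bar u=\bar f-\nabla\bar p$, we find
\begin{align*}
Y_{tt}+\M Y=(v_t+\bar u\cdot\nabla v+v\cdot\nabla\bar u)\circ\bX .
\end{align*}
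So the equation in \eqref{lineuler} holds with $F=f\circ\bX$ as soon as
\begin{align}\label{eulerv}
\PP(v_t+\bar u\cdot\nabla v+v\cdot\nabla\bar u-f)=0 .
\end{align}
We make three choices of $v$. In each of them $F$ is supported in $\K$.

(a) Let $\mathcal T\mu=\mu_t+\bar u\cdot\nabla\mu+(\nabla\bar u)^\top\mu$ be the transport operator for one-forms. It maps gradients to gradients, and
\begin{align*}
\partial_t\big((\nabla\bX)^\top\mu\circ\bX\big)=(\nabla\bX)^\top(\mathcal T\mu)\circ\bX.
\end{align*}
Define $\mu$ by $(\nabla\bX)^\top\mu\circ\bX=\chi z_1$, and take $v=\PP\mu$. Then $(\mathcal T\mu)\circ\bX$ is supported in $\supp\chi_t$. Since $v_t+\bar u\cdot\nabla v+v\cdot\nabla\bar u=\mathcal Tv+Wv$, equation \eqref{eulerv} holds with $f=\mathcal T\mu+Wv$. The final state is $(z_0',z_1)$ for some $z_0'\in V^\infty$.

(b) For $w\in\mathcal W$, take $v=\kappa(t)\PP w$ and $f=\kappa'(t)w$, where $\kappa$ is smooth, supported in $I_0$, and has integral $1$. The final state is $(\PP w,0)$.

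(c) For $A$ as in \eqref{hodge}, take $v=\bX_*\dv(\chi_tA)$ and $f=v_t+\bar u\cdot\nabla v+v\cdot\nabla\bar u$. The final state is $(\dv A,0)$.

To conclude, choose $w\in\mathcal W$ such that $z_0-z_0'-\PP w$ is orthogonal to $\mathcal H$. By \eqref{hodge} this field has the form $\dv A$. The sum of the three solutions satisfies \eqref{lineuler}.
\end{proof}

The fields cannot be treated as a perturbation of Lemma \ref{l:euler}, however small they are, because the terms $D_k^2Y$ lose derivatives. The next lemma uses the moving region to control the full system, up to a smoother error and a small one.

\begin{lemma}\label{l:high}
There exist linear maps $\xi\mapsto F\in\U$, $\xi\mapsto z\in V^{s+1}\times V^{s+1}$ and $\xi\mapsto z'\in\E^s$, defined on $\E^s$, such that $LF=\xi-z-z'$ and
\begin{align*}
\|F\|_\U+\|z\|_{s+1}\leq C\|\xi\|_{\E^s},\qquad \|z'\|_{\E^s}\leq C\beta\|\xi\|_{\E^s}.
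\end{align*}
\end{lemma}

\begin{proof}
We may assume $\|\xi\|_{\E^s}=1$. Let $Y$ solve \eqref{lin} with $S=0$ and $(Y,Y_t)(1)=\xi$. By Lemma \ref{l:lin}, $|Y|_s\leq C$ and
\begin{align*}
\Box Y+\M Y=\bn q,\qquad \|q\|_{s+1}\leq C,
\end{align*}
where $q$ has zero mean. We cut $Y$ off and restore the constraint by setting
\begin{align*}
\widetilde Y=\bP(\chi Y)=\chi Y-\bn r .
\end{align*}
Since $Y$ is tangent, the function $r$, normalized to have zero mean, solves the Neumann problem
\begin{align*}
\dv_{\bX}\bn r=\bn\chi\cdot Y\quad\text{in }\Omega,\qquad n(\bX)\cdot\bn r=0\quad\text{on }\partial\Omega .
\end{align*}
The coefficients are smooth in $(t,a)$, and no derivative of $Y$ appears on the right. Therefore $r\in C^1([0,1];H^{s+2})\cap C^2([0,1];H^{s+1})$, and
\begin{align}\label{r}
\|r\|_{s+2}+\|r_t\|_{s+2}\leq C .
\end{align}
Thus $\widetilde Y\in\Z^s$ is tangent. It vanishes near $t=0$ and coincides with $Y$ near $t=1$.

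We now use the identities
\begin{align*}
\Box(\chi Y)&=\chi\Box Y+\chi_{tt}Y+2\chi_tY_t-\sum_k\big(2(D_k\chi)D_kY+(D_k^2\chi)Y\big),\\
\chi\bn q&=\bn(\chi q)-q\bn\chi,\\
\Box\bn r&=\bn\Box r+[\partial_t^2,\bn]r-\sum_k[D_k^2,\bn]r .
\end{align*}
Since $\bP\,\bn=0$, they give $\bP(\Box\widetilde Y+\M\widetilde Y)=\bP(F+S_1+S_2)$, where
\begin{align*}
F&=\chi_{tt}Y+2\chi_tY_t,\\
S_1&=-q\bn\chi-[\partial_t^2,\bn]r-\M\bn r,\\
S_2&=\sum_k\big([D_k^2,\bn]r-2(D_k\chi)D_kY-(D_k^2\chi)Y\big).
\end{align*}

The function $F$ is supported in $\supp\chi_t$, so $F\in\U$ and $\|F\|_\U\leq C$. The term $[\partial_t^2,\bn]r$ is a combination of $\nabla r$ and $\nabla r_t$ with smooth coefficients. Hence $\|S_1\|_{s+1}\leq C$ by \eqref{r}. The commutator $[D_k^2,\bn]$ is a second order operator in space, whose coefficients are $O(\beta^2)$ in $C^s$. Also, $D_k\chi$ and $D_k^2\chi$ are $O(\beta)$ in $C^s$. Hence $\|S_2\|_s\leq C\beta$.

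By uniqueness in Lemma \ref{l:lin}, $L(F+S_1+S_2)=\xi$. We take $z=LS_1$ and $z'=LS_2$. Their bounds follow from \eqref{linest}, with $\sigma=s+1$ and $\sigma=s$ respectively.
\end{proof}

The two lemmas combine to solve the linear problem.

\begin{theorem}\label{t:lin}
There exist $\beta_0,C>0$ such that, whenever $\beta\leq\beta_0$, there is a linear map $\mathcal R:\E^s\to\U$ with $L\mathcal R=I$ and $\|\mathcal R\|\leq C$.
\end{theorem}

\begin{proof}
Let $\lambda>0$. The unit ball of $V^{s+1}\times V^{s+1}$ is precompact in $V^s\times V^s$, where smooth fields are dense. Hence there is a finite dimensional subspace of $V^\infty\times V^\infty$ whose $H^s$-orthogonal projection $\Pi$ satisfies
\begin{align*}
\|z-\Pi z\|_s\leq\lambda\|z\|_{s+1}.
\end{align*}
This subspace does not depend on the fields $B_k^0$. Since $\|D_k\zeta\|_s\leq C\beta\|\zeta\|_{s+1}$, we also have
\begin{align}\label{pi}
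\|z-\Pi z\|_{\E^s}\leq(C\lambda+C_\lambda\beta)\|z\|_{s+1}.
\end{align}

Apply Lemma \ref{l:euler} to a basis of the range of $\Pi$. By linearity we obtain smooth functions $F_z\in\U$ and $Y_z$ which satisfy \eqref{lineuler} with final state $\Pi z$. They are bounded in $C([0,1];H^{s+2})$ by $C_\lambda\|z\|_{s+1}$. The function $Y_z$ solves \eqref{lin} with $S=F_z-\sum_kD_k^2Y_z$. So \eqref{linest} gives
\begin{align}\label{low}
\|LF_z-\Pi z\|_{\E^s}\leq C_\lambda\beta\|z\|_{s+1}.
\end{align}

Given $\xi\in\E^s$, let $F$, $z$ and $z'$ be as in Lemma \ref{l:high}, and set $\mathcal R_0\xi=F+F_z$. Then
\begin{align*}
L\mathcal R_0\xi-\xi=(LF_z-\Pi z)-(z-\Pi z)-z'.
\end{align*}
By \eqref{pi}, \eqref{low} and Lemma \ref{l:high}, $\|L\mathcal R_0-I\|\leq C\lambda+C_\lambda\beta$. We choose first $\lambda$ and then $\beta_0$ so that this is at most $1/2$, and we take $\mathcal R=\mathcal R_0(L\mathcal R_0)^{-1}$.
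\end{proof}

\section{Controllability results}\label{s:control}

We first solve the nonlinear problem for small data and for diffeomorphisms close to the identity. It is essential that the smallness threshold does not depend on the fields.

\begin{lemma}\label{l:local}
There exists $\delta_0>0$, depending only on $\Omega$, $\omega$, $m$, $g$ and $s$, with the following property. If $u^0,u^1,B_k^0\in V^\infty$, $\vartheta^0\in C^\infty(\Ob)$ and $\phi\in\D_0$ satisfy
\begin{align}\label{small}
\beta+\|u^0\|_s+\|u^1\|_s+\|\vartheta^0\|_s+\|\phi-\id\|_{s+1}\leq\delta_0,
\end{align}
then there is $f\in C([0,1];H^s)$, with compact support in $(0,1)\times\omega$, for which the solution of \eqref{sys} exists on $[0,1]$ and satisfies $u(1)=u^1$ and $X(1)=\phi$.
\end{lemma}

\begin{proof}
We start with the estimate
\begin{align}\label{DP}
\|D_k\PP v\|_s\leq C\big(\|v\|_s+\|D_kv\|_s\big).
\end{align}
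It follows from \eqref{divcurl} applied to $D_k\PP v$, because
\begin{gather*}
\dv D_k\PP v=[\dv,D_k]\PP v,\qquad n\cdot D_k\PP v=-(D_kn)\cdot\PP v\quad\text{on }\partial\Omega,\\
\curl D_k\PP v=\curl D_kv+[\curl,D_k](\PP v-v).
\end{gather*}

Let $X$ be the solution of \eqref{lag} with data $(\id,u^0)$ at $t=0$ and source $S$, and define
\begin{align*}
E(u^0,S)=\big(\PP(X(1)-\id),\ \PP X_t(1)\big).
\end{align*}
By Theorem \ref{t:wp} and \eqref{DP}, $E$ takes its values in $\E^s$ and is of class $C^2$ on a ball centered at $(0,\bar S)$. The radius of the ball and the bounds on the derivatives do not depend on the fields. Moreover, $E(0,\bar S)=0$, $\partial_SE(0,\bar S)=L$ by Lemma \ref{l:lin}, and $\|\bar S\|_s\leq C\beta$.

The target is $\xi^*=(\PP(\phi-\id),\PP(u^1\circ\phi))$. By \eqref{small}, $\|\xi^*\|_{\E^s}\leq C\delta_0$. We take $\delta_0\leq\beta_0$ and consider the map
\begin{align*}
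\Theta(\xi)=\xi-E(u^0,\vartheta^0g+\mathcal R\xi)+\xi^*,\qquad \xi\in\E^s .
\end{align*}
Since $L\mathcal R=I$, we have
\begin{align*}
\|\Theta(0)\|_{\E^s}\leq C_1\delta_0,\qquad \|d\Theta(\xi)\|\leq C_1\big(\delta_0+\|\xi\|_{\E^s}\big).
\end{align*}
For $\delta_0$ small, $\Theta$ is therefore a contraction of the closed ball of radius $2C_1\delta_0$ into itself. Its fixed point gives a control $F=\mathcal R\xi\in\U$ such that $E(u^0,\vartheta^0g+F)=\xi^*$. The corresponding solution satisfies $\sup_t|X-\bX|_s\leq C\delta_0$.

By Theorem \ref{t:wp}(3), $X(t)\in\D^s$, and we obtain a solution of \eqref{sys} with $f=\bar f+F\circ X^{-1}$. The set $\K$ is compact, $\bX(t,a)\in\omega$ on $\K$, and $X$ is uniformly close to $\bX$. Hence $f$ has compact support in $(0,1)\times\omega$ when $\delta_0$ is small.

It remains to identify the final state. The map $\psi\mapsto\PP(\psi-\id)$, from $\D^s$ to $V^s$, has the identity as its differential at $\id$. So it is a diffeomorphism on a neighborhood of $\id$ in $\D^s$. For $\delta_0$ small, this neighborhood contains $X(1)$ and $\phi$, and the first component of $E=\xi^*$ gives $X(1)=\phi$. The differential of the same map at $\phi$ is the restriction of $\PP$ to $T_\phi$, which is therefore injective. Both $X_t(1)$ and $u^1\circ\phi$ belong to $T_\phi$, so the second component gives $X_t(1)=u^1\circ\phi$. That is, $u(1)=u^1$.
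\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $(u,B_k,\vartheta,p,f)$ solves \eqref{sys} on $[0,1]$, then
\begin{align*}
\big(\varepsilon^{-1}u,\ \varepsilon^{-1}B_k,\ \varepsilon^{-2}\vartheta,\ \varepsilon^{-2}p,\ \varepsilon^{-2}f\big)(t/\varepsilon,x)
\end{align*}
solves it on $[0,\varepsilon]$, with the same final flow map.

Let $u^0$, $u^1$, $B_k^0$ and $\vartheta^0$ be arbitrary smooth data, and suppose first that $\|\phi-\id\|_{s+1}\leq\delta_0/2$. For every sufficiently small $\varepsilon$, the data $\varepsilon u^0$, $\varepsilon u^1$, $\varepsilon B_k^0$, $\varepsilon^2\vartheta^0$ and $\phi$ satisfy \eqref{small}. By Lemma \ref{l:local} and the scaling, we can achieve $u(\varepsilon)=u^1$ and $X(\varepsilon)=\phi$ for every sufficiently small $\varepsilon$. We call this a step. The state at the end of a step is $(u^1,\phi_*B_k^0,\vartheta^0\circ\phi^{-1})$, which is smooth. So another step may follow.

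Now let $\phi\in\D_0$ be arbitrary, and let $(\psi_\tau)_{\tau\in[0,1]}$ be a smooth path of volume preserving diffeomorphisms from $\id$ to $\phi$. For $N\geq2$ large enough, each $\phi_i=\psi_{i/N}\circ\psi_{(i-1)/N}^{-1}$ belongs to $\D_0$ and satisfies $\|\phi_i-\id\|_{s+1}\leq\delta_0/2$. We perform $N$ steps, with the diffeomorphisms $\phi_1,\dots,\phi_N$, with zero intermediate velocities, and with total duration less than $T$. The resulting flow map is $\phi_N\circ\dots\circ\phi_1=\phi$.

To use up the remaining time, consider the state reached after the first step. A step with $\phi=\id$ and zero final velocity brings this state back to itself, in any sufficiently short time. We insert finitely many such steps so that the total duration is exactly $T$. The force vanishes near the ends of every step, so it belongs to $C([0,T];H^s)$. This completes the proof.
\end{proof}

\begin{remark}
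Theorem \ref{t:main} has the following further consequences.
\begin{enumerate}
\item For $m=0$ and $g\neq0$, the inviscid Boussinesq system can be driven by a localized force, with no heat source, from $(u^0,\vartheta^0)$ to $(u^1,\vartheta^0\circ\phi^{-1})$, for any $\phi\in\D_0$.
\item For $m=0$ and $g=0$, a perfect fluid can carry any set $G\subset\Ob$ exactly onto $\phi(G)$. In contrast with \cite{GH1,GH2}, the particles of $G$ are allowed to cross the control region.
\item Let $\Omega=\TT^d$, $m=d$, $g=0$, and let the $B_k$ be the columns of the deformation gradient. Then \eqref{sys} describes an incompressible neo-Hookean solid \cite{Ebin}. Any smooth configuration in $\D_0$, with any smooth velocity, can be driven to any other, in any time and from any open set. By contrast, the linearization at rest is a wave equation with finite speed of propagation.
\end{enumerate}
\end{remark}

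\begin{remark}
The data in Theorem \ref{t:main} are smooth, while the force has finite, although arbitrarily high, regularity. We do not know whether it can be chosen of class $C^\infty$ when the fields are nonzero. The controls constructed here are large when $T$ is small, even for small data, since the whole fluid has to cross $\omega$.
\end{remark}

\section{Localized solutions and necessity of the assumptions}\label{s:loc}

We finish with two obstructions. The first one explains why we could not linearize at rest. Let $\Omega=\TT^d$ and suppose that $\omega$ does not meet a slab $\{x_2\in I\}$, where $I$ is an open interval. For $b\in C_c^\infty(I)$, the field $z=b(x_2)e_1$ is divergence free, satisfies $\partial_1z=0$ and vanishes in $\omega$. It is a stationary solution of \eqref{memory} with $f=0$, and it can be concentrated as close as we wish to a plane $\{x_2=\text{const}\}$. Multiplying \eqref{memory} by $z$, we obtain
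\begin{align*}
\frac{d}{dt}\int_{\TT^d}u\cdot z\,dx=\int_{\TT^d}f\cdot z\,dx=0
\end{align*}
for every control supported in $\omega$. So the linearized equation has infinitely many conserved quantities, and it is not approximately controllable in any time. These solutions play the role of the waves localized along vertical characteristics in \cite{BM}. The motion of Section \ref{s:motion} carries them into $\omega$.

The second obstruction is the classical one for the Euler equations \cite{Coron,Glass}. It shows that the hypothesis on $\omega$ cannot be weakened. Suppose that $\omega$ does not meet a component $\Gamma_0$ of $\partial\Omega$, and take $u^0=0$, $B_k^0=0$ and $\vartheta^0=0$. The flow preserves $\Gamma_0$, and $f=0$ there. By Kelvin's theorem, the circulation of $u(T)$ along every closed curve in $\Gamma_0$ is zero.

On the other hand, let $\nu$ be a smooth field tangent to $\partial\Omega$, with nonzero circulation along one such curve. Let $A=\varrho\,(\nu\otimes\nabla\varrho-\nabla\varrho\otimes\nu)$. Then $u^1=\dv A$ belongs to $V^\infty$ and equals $\nu$ on $\partial\Omega$, so it cannot be reached. Consequently, \eqref{sys} is exactly controllable in the Lagrangian sense if and only if the nonempty open set $\omega$ meets every component of $\partial\Omega$.

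\end{document}
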